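\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{mirabolic}}
\newtheorem*{corC}{Corollary \ref{typeA1}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Kir}{Kir}
\DeclareMathOperator{\Pol}{Pol}
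\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Invariant norms on Kirillov modules]{$G$-valued crystalline representations and invariant norms on Kirillov modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of the Breuil--Schneider conjecture for the Kirillov modules of an arbitrary quasi-split $p$-adic group. If a generic locally algebraic representation satisfies Emerton's condition, then its Kirillov module has a Borel-invariant norm. There is no restriction on the prime, the base field, the weight or the ramification. The proof is local. It combines vector bundles on the Fargues--Fontaine curve with a residue map which turns products of Lubin--Tate periods into $p$-adic distributions.
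\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $H$ be a split reductive group over a $p$-adic field $K$. A crystalline representation of $\Gamma_K$ of regular Hodge type, valued in the dual group of $H$, determines a locally algebraic representation $\pi\otimes V$ of $H(K)$. Schneider--Teitelbaum \cite{ST} and Breuil--Schneider \cite{BS} conjecture that $\pi\otimes V$ has a non-zero unitary completion. For $\mathrm{GL}_n$, patching reduces many cases of this to the automorphy of components of local deformation rings \cite{CEGGPS, Py}. The geometry of such components is the subject of \cite{Le} for minuscule types and of \cite{BLL} for some higher weights. For a general group this route is not available. Discrete series were treated by Sorensen \cite{So}, but principal series are much harder. Even for $\mathrm{GL}_2(K)$ with $K\ne\Qp$, the local results of \cite{KdS, AKdS, As} restrict the weight or the ramification.

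In this paper we construct invariant norms, for all quasi-split groups, on the part of $\pi\otimes V$ which is seen by Whittaker functions on the torus. Let $G$ be the group of $\Qp$-points of a quasi-split connected reductive group over $\Qp$. By Weil restriction, this includes all quasi-split groups over all $p$-adic fields. Let $B=TN$ be a Borel subgroup and let $N'$ be the group of points of the derived group of $N$. For a smooth representation $\pi$, let $\Kir(\pi)$ be the image of $\pi$ in $\prod_\psi\pi_{N,\psi}$, where $\psi$ runs over the non-degenerate characters of $N$. For an irreducible algebraic representation $V$, the \emph{Kirillov module} of $\pi\otimes V$ is the representation
$$
\Kir(\pi,V):=\Kir(\pi)\otimes V^{N'}\otimes\delta_{N'}^{-1}
$$
of $B/N'$. The twist by the modulus character makes $T$ act through the Hecke operators on the invariants of a compact open subgroup of $N'$. Invariants of this kind underlie the functors of Breuil \cite{Br} and Z\'abr\'adi \cite{Za}, and \cite{BHHMS1} predicts that one finds in them the tensor product of the fundamental representations of the Galois parameter.

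\begin{thmA}
Let $\pi$ be an irreducible generic representation of $G$ and let $V$ be an irreducible algebraic representation. If $\pi\otimes V$ satisfies Emerton's condition, then $\Kir(\pi,V)$ admits a $B$-invariant norm.
\end{thmA}

Emerton's condition is necessary for $\pi\otimes V$ to have a $G$-invariant norm. We show that it says exactly that the Newton point of $\pi$ lies in the Hodge polytope of $V$ (Proposition \ref{emerton}). For unramified representations of split groups, this is the condition under which \cite[\S 6]{BS} attaches to $\pi\otimes V$ crystalline representations valued in the dual group. In \S\ref{qs} the theorem is proved for all subrepresentations of parabolic inductions which satisfy the polytope condition.

The theorem is reduced to a statement about the mirabolic group $P_L=L\rtimes L^\times$ of a $p$-adic field $L$. Fix a uniformizer $\varpi$, and an integer $h_\sigma\ge1$ for each $\sigma:L\to\Qb$. Put $h=\sum h_\sigma$. Let $\Pol$ be the span of the functions $\prod_\sigma\sigma(z)^{a_\sigma}$ on $L$ with $0\le a_\sigma<h_\sigma$. Let $\cA$ be a commutative $\Qb$-algebra of dimension $m\ge1$, and let $\chi:L^\times\to\cA^\times$ be a smooth homomorphism whose image spans $\cA$. The \emph{slopes} $s_1,\dots,s_m$ of $\chi$ are the valuations of the eigenvalues of $\chi(\varpi)$ on $\cA$, where $\val(\varpi)=1$. Consider the condition
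\begin{equation}\label{WA}
\sum_{j\in S}s_j\ge(|S|-1)h\qquad\text{for all }S\subset\{1,\dots,m\}.\tag{WA}
\end{equation}
These are the Newton--Hodge inequalities for the Hodge type $(0,h_\sigma,\dots,h_\sigma)_\sigma$, a multiple of a minuscule cocharacter at each $\sigma$.

Let $\cK(\chi)$ be the span of the functions $x\mapsto\alpha(\chi(x))\,\omega_L(x)\,\phi(x)$ on $L^\times$, with $\alpha\in\cA^\vee$ and $\phi\in C_c^\infty(L)$. Here $\omega_L$ is the modulus of $L$. Given a non-trivial smooth character $\psi$ of $L$, an element $(b,a)\in P_L$ acts on $\cK(\chi)$ by $f(x)\mapsto\psi(bx)f(ax)$, and on $\Pol$ by $Q(z)\mapsto Q((z-b)/a)$.

\begin{thmB}
If $\chi$ satisfies \eqref{WA}, then $\cK(\chi)\otimes\Pol$ admits a $P_L$-invariant norm.
\end{thmB}

Kirillov models of $\mathrm{GL}_2$ have $m\le2$. In Theorem \ref{main}, $m$ can be the size of the Weyl orbit of any fundamental coweight, so we need all $m$. When $N'$ is trivial, we recover the conjecture itself.

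\begin{corC}
Suppose that $N$ is abelian, for example $G=\mathrm{GL}_2(L)$, and let $\pi$ be irreducible and generic. Then $\pi\otimes V$ has a $G$-invariant norm if and only if it satisfies Emerton's condition.
\end{corC}

\begin{rmk}
If $N'\neq1$, then $\Kir(\pi,V)$ is a twist of a subquotient of $\pi\otimes V$ and not a quotient. Theorem \ref{main} does not then produce a norm on $\pi\otimes V$, and we do not prove the full conjecture in that case.
\end{rmk}

For $L=\Qp$, the proof of Theorem \ref{mirabolic} is essentially the method of Berger--Breuil \cite{BB} and Colmez \cite{Co}: the crystalline periods of a Galois representation are functions on the cyclotomic disc, hence distributions on $\Z_p$. For $L$ of degree $d>1$, the periods are functions of one Lubin--Tate variable, whereas distributions on $\cO_L$ are functions of $d$ variables. The two are related by Fargues' Abel--Jacobi map \cite{Fa} from a product of $d$ perfectoid Lubin--Tate discs to the space of characters of $L$. This map was used in \cite{BHHMS2, Du} to construct multivariable $(\varphi,\cO_L^\times)$-modules.

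Our main new tool is a way to push functions forward along this map, with control of their growth and of their jets at the smooth characters. The fibres are not compact and carry no $p$-adic Haar measure. We replace integration by an alternating sum of constant terms over the affine symmetric group. The sum satisfies a reciprocity law, so it defines a functional on a top local cohomology module of the Iwasawa algebra. By duality it gives a distribution.

In \S2 we construct the periods in one variable. In \S3 we construct the residue map and apply it to products of these periods. In \S4 we deduce the theorems above.

\subsection{Notations and conventions}

Representations have coefficients in $\Qb$, and norms are ultrametric. We normalize $|p|=p^{-1}$ and $v_p(p)=1$ on $\Cp$. Modulus characters take values in $p^{\Z}\subset\Qb^\times$. We fix a square root of $p$, and write $i_P^G$ and $r_P$ for normalized induction and restriction.

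Until the end of \S\ref{mir}, $L\subset\Qb$ has degree $d$ and residue field $k$ of order $q=p^f$. Thus $|\varpi|=q^{-1/d}$ and $\omega_L(\varpi)=q^{-1}$. We fix $(h_\sigma)$ and a pair $(\cA,\chi)$ satisfying \eqref{WA}. Choose $U=1+\varpi^c\cO_L\subset\ker\chi$ with $c\geq 1$. We use the Lubin--Tate group with logarithm $\sum_{n\ge0}\varpi^{-n}T^{q^n}$, for which $[\varpi](T)\equiv T^q\bmod\varpi$.

Let $E/\Qp$ be a finite Galois extension which contains $L$ and the $\varpi^c$-torsion of this group, and over which $(\cA,\chi)$ is defined. In \S\S2--3 we regard $\cA$ as an $E$-algebra with a fixed norm. Let $\breve E$ be the completed maximal unramified extension of $E$. It has ring of integers $\cO$, maximal ideal $\fp=(\varpi_E)$ and residue field $\F$. The letter $C$ denotes constants which may change from line to line.

\section{Lubin--Tate periods}

The goal of this section is Proposition \ref{sections}, which is the only place where \eqref{WA} is used. It provides $\cA$-valued functions of one variable which lie on the line spanned by $\chi(y)$ at the torsion point labelled by $y$.

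\subsection{Rings of series}

For $r\in\mathbb R_{>0}^n$, let $\mathbf M_r$ be the space of formal sums $F=\sum_{a\in\mathbb Q^n}c_au^a$, $c_a\in\breve E$, for which
$$
|F|_r:=\sup_a|c_a|\exp(-a\cdot r)
$$
is finite. The closure $\mathbf D_r$ of the finite sums is a Banach algebra with multiplicative norm, and $\mathbf M_r$ is a Banach module over it. Put $\CT(F)=c_0$. We say that $F\in\mathbf D_r$ has \emph{leading term} $c_au^a$ at $r$ if $|F-c_au^a|_r<|F|_r$. Let $\cR_n$ be the $(p,u_1,\dots,u_n)$-adic completion of $\cO[u_1^{1/p^\infty},\dots,u_n^{1/p^\infty}]$. It is contained in every $\mathbf D_r$, and it is the ring of ramified Witt vectors of the perfect ring $\cR_n/\fp$.

\begin{defn}
A formal sum $F$ is \emph{tempered} if, for some $C,M,\epsilon>0$,
$$
|F|_r\le C\prod_ir_i^{-M}\exp(-\epsilon r_i)\qquad\text{for all }r.
$$
For fixed $(M,\epsilon)$, the best constant $C$ is a norm. A sequence of tempered series \emph{converges} if it does so for one of these norms.
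\end{defn}

Let $\mathbf F$ be a completed algebraic closure of $\F((u))$, and put $\bA=W_{\cO_E}(\cO_{\mathbf F})\supset\cR_1$. Let $Y$ be the locus $pu\ne0$ in $\mathrm{Spa}\,\bA$, with Frobenius $\varphi_E$, and put $\bB=\cO(Y)$; see \cite{FF}. Embed $\mathbf F$ in the Hahn field $\F((u^{\mathbb Q}))$. Elements of $\bA$ then become formal sums with coefficients in $\cO$ and non-negative exponents, and the multiplicative Gauss norms of $\bB$ become the $|\cdot|_r$. We therefore regard $\bB$ as a subspace of every $\mathbf M_r$.

\subsection{Torsion points}

The group $L^\times$ acts on $k[[u^{1/p^\infty}]]$, with $\gamma^*u=[\gamma](u)$ for $\gamma\in\cO_L\setminus\{0\}$. By functoriality it acts linearly on $\cO_L[[u^{1/p^\infty}]]$ and on $\cR_1$, and $\varpi^*$ is the substitution $u\mapsto u^q$. The element $T=\lim_n[\varpi^n](u^{q^{-n}})$ satisfies
$$
T\equiv u\bmod\varpi,\qquad\gamma^*T=[\gamma](T),\qquad\log T=\lambda:=\sum_{n\in\Z}\varpi^{-n}u^{q^n},
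$$
where $\log$ is the Lubin--Tate logarithm. In particular, $\gamma^*\lambda=\gamma\lambda$.

Suppose that $\sigma$ induces the $p^{j(\sigma)}$-th power map on $k$, with $0\le j(\sigma)<f$. Define $T_\sigma$ and $\lambda_\sigma$ by applying $\sigma$ to the coefficients of $T$ and $\lambda$ and substituting $u^{p^{j(\sigma)}}$ for $u$. This operation is induced by $\varphi^{j(\sigma)}\otimes\sigma$, where $\varphi$ is the Witt vector Frobenius, so it commutes with $\gamma^*$. Put $T_{\sigma,n}=(\varpi^n)^*T_\sigma$.

A \emph{point} is a continuous $\cO$-algebra map from $\cR_1$ to a complete algebraically closed extension of $\Cp$ which does not kill $u$. The values of the $T_{\sigma,n}$ identify points with non-zero elements of the universal cover of the $\sigma$-conjugate Lubin--Tate group. So the zeros of $\lambda_\sigma$ form an $L^\times$-torsor. We write them as $y\be_\sigma$, $y\in L^\times$, where $\be_\sigma$ generates the Tate module. Then $F(y\be_\sigma)=(y^*F)(\be_\sigma)$.

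For $y\in L^\times/U$ and $n=-\val(y)-c$, the value $T_{\sigma,n}(y\be_\sigma)\in E$ is a torsion point of exact order $\varpi^c$. Define
$$
\xi_{\sigma,y}=T_{\sigma,n}-T_{\sigma,n}(y\be_\sigma)\in\cR_1.
$$
Its zeros are the points of $yU\be_\sigma$. Its constant term is non-zero, so $|\xi_{\sigma,y}|_r$ is bounded below independently of $r$. Finally, put
$$
J=\prod_\sigma\lambda_\sigma^{h_\sigma},\qquad Z_n=\prod_\sigma T_{\sigma,n}^{h_\sigma},\qquad\kappa_n=(\varpi^n)^*(J/Z_0).
$$

\begin{lemma}\label{divisors}
\begin{enumerate}
\item The $\xi_{\sigma,y}$ have pairwise disjoint divisors on $Y$. The divisors of $J$, $Z_n$ and $\kappa_n$ are the sums of $h_\sigma\dv\xi_{\sigma,y}$ over all pairs $(\sigma,y)$, over those with $\val(y)\ge-n$, and over those with $\val(y)<-n$, respectively.
\item The function $r^{1/d}|\lambda_\sigma|_r$ is bounded above and below by positive constants.
\item If $F$ is tempered, then $\kappa_nF\to F$ as $n\to\infty$.
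\end{enumerate}
\end{lemma}

\begin{proof}
By Weierstrass preparation, $T_{\sigma,n+1}/T_{\sigma,n}$ is a unit times the product of the $\xi_{\sigma,y}$ with $\val(y)=-n-1$. We also have $\lambda_\sigma=\lim\sigma(\varpi)^{-n}T_{\sigma,n}$, and $T_{\sigma,-n}$ is invertible on a given closed annulus for large $n$. This gives the divisors. For fixed $\sigma$, disjointness is clear.

To compare different $\sigma$, let $R=k[[u^{1/p^\infty}]]$, the tilt of the ring of integers $\cO_{L_\infty}$ of the completed Lubin--Tate tower. If $x$ is a zero of $\lambda_\sigma$, then $x\circ(\varphi^{j(\sigma)}\otimes\sigma)$ factors through $\theta\circ\varphi^{fn}:W(R)\otimes_{W(k)}\cO_L\to\cO_{L_\infty}$ for some $n$. Now $\theta$ is already surjective on $W(R)$, and the Frobenius translates of its kernel are distinct. So $x|_{W(R)}$ determines $j(\sigma)$, $n$ and the induced embedding of $\cO_{L_\infty}$. It therefore determines $\sigma$. This proves (1).

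Part (2) follows from $|\lambda_\sigma|_{qr}=|\varpi|\,|\lambda_\sigma|_r$.

For (3), note that $|T_\sigma|_r\to0$, and hence $|\kappa_0-1|_r\to0$, as $r\to\infty$. For $r\le1$ we have $|\kappa_0|_r\le Cr^{-h/d}$. Since $|\kappa_n-1|_r=|\kappa_0-1|_{q^nr}$, the supremum of $\min(1,r)^{1+h/d}|\kappa_n-1|_r$ tends to zero.
\end{proof}

\subsection{Series of type $\chi$}

\begin{defn}
An element $F\in\cA\otimes_E\bB$ has \emph{type $\chi$} if, for every pair $(\sigma,y)$, there is $a\in\bB$ with $F\equiv a\chi(y)\bmod\xi_{\sigma,y}^{h_\sigma}$. The class of $a$ in $\bB/\xi_{\sigma,y}^{h_\sigma}$ is the \emph{value} of $F$ at $(\sigma,y)$. We say that $F$ has \emph{growth $\chi$} if $|\chi(\varpi)^nF|_r$ is bounded uniformly for $n\in\Z$ and $q^{-n}\le r\le q^{1-n}$.
\end{defn}

\begin{prop}\label{sections}
For every finite set $\Omega$ of pairs $(\sigma,y)$, there is a series of type $\chi$ and growth $\chi$ whose value at each pair in $\Omega$ is $1$.
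\end{prop}

\begin{proof}
We follow the proof of Fargues--Fontaine that weakly admissible implies admissible \cite[Ch.~10]{FF}. The local sections of type $\chi$ form a vector bundle $\mathcal M\subset\cA\otimes_E\cO_Y$. Let $N$ be the residue degree of $E/L$. On series with coefficients in $E$ we have $\varphi_E=(\varpi^N)^*$. So $\chi(\varpi)^{-N}\varphi_E$ preserves $\mathcal M$, and $\mathcal M$ descends to a bundle $\cE(\cA)$ on $Y/\varphi_E^{\Z}$. The divisor of $J$ has degree $[E:L]h$ on this curve, so
\begin{equation}\label{degree}
\deg\cE(\cA)=[E:L]\Big(\sum_js_j-(m-1)h\Big).
\end{equation}

We claim that $\cE(\cA)$ has no negative Harder--Narasimhan slope. Otherwise, let $\mathcal F$ be its part of slope $\ge0$, so that $\cE(\cA)/\mathcal F$ has negative degree. Let $\mathcal V$ be the saturation in $\cA\otimes_E\cO_Y$ of the pullback of $\mathcal F$. Every $\gamma^*$ extends to a continuous $\F$-automorphism $g$ of $\mathbf F$. For any such $g$, the operator $\chi(\gamma)^{-1}g$ preserves $\mathcal M$ and commutes with Frobenius. By uniqueness of the Harder--Narasimhan filtration, it preserves $\mathcal V$.

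The point $\be_{\mathrm{id}}$ identifies $\mathbf F$ with the tilt of $\Cp$. The inertia group $I_E$ acts on $\mathbf F$ by automorphisms $g$ as above, with $\gamma\in U$. At the point of $Y$ given by $\Cp$, the completed local ring is $B_{\mathrm{dR}}^+$, and $B_{\mathrm{dR}}^{I_E}=\breve E$. An $I_E$-stable subspace of $\cA\otimes_EB_{\mathrm{dR}}$ is thus defined over $\breve E$. Since $Y$ is connected, $\mathcal V=V_0\otimes_{\breve E}\cO_Y$ for a proper subspace $V_0\subset\cA\otimes_E\breve E$.

The subspace $V_0$ is stable under $\chi(L^\times)$, so it is an ideal. It is then also stable under $\varphi_E$, so it is defined over $E$. Let $\cA'$ be the corresponding quotient of $\cA$. The image of $\mathcal M$ in $\cA'\otimes_E\cO_Y$ is the sheaf of sections of type $\chi$, and therefore $\cE(\cA)/\mathcal F=\cE(\cA')$. By \eqref{degree} for $\cA'$ and by \eqref{WA}, this bundle has non-negative degree. This contradiction proves the claim.

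By the classification theorem \cite[Th.~8.2.10]{FF}, $\cE(\cA)$ is a sum of bundles $\cO(s)$ with $s\ge0$, so it is generated by its global sections. These are the $F$ of type $\chi$ with $\varphi_EF=\chi(\varpi)^NF$. They have growth $\chi$, because $|\varphi_EF|_r=|F|_{q^Nr}$. Their values generate the unit ideal of $\prod_\Omega\bB/\xi_{\sigma,y}^{h_\sigma}$, and $\bA[1/p]$ surjects onto this ring. A suitable $\bA[1/p]$-linear combination of them has the required properties.
\end{proof}

\section{A residue map}

In this section we attach a distribution $\mu_F$ on $\cO_L$ to each tempered series $F$ in $d$ variables. We then compute $\mu_F$ on locally polynomial functions when $F$ is a product of series of type $\chi$. The outcome is Theorem \ref{distribution}.

Put $\cR=\cR_d$ and $\Lambda=\cO[[\cO_L]]$. Let $D$ be the algebra of $\breve E$-valued locally $\Qp$-analytic distributions on $\cO_L$. It is the algebra of functions on the open polydisc attached to $\Lambda$. Define $\partial_\sigma\in D$ by $\log[b]=\sum_\sigma\sigma(b)\partial_\sigma$. Let $\LP_n$ be the space of $\Cp$-valued functions on $\cO_L$ which lie in $\Cp\otimes\Pol$ on each coset of $\varpi^n\cO_L$. Then
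$$
\LP:=\bigcup_n\LP_n=\bigoplus_\eta\eta\cdot(\Cp\otimes\Pol),
$$
where $\eta$ runs over the smooth characters of $\cO_L$. Every multiple of $\partial_\sigma^{h_\sigma}$ vanishes on $\LP$.

\subsection{The Abel--Jacobi character}

The affine symmetric group $\widetilde S_d$ acts on formal sums by the substitutions $u_i\mapsto u_{\tau(i)}^{q^{n_i}}$, with $\tau\in S_d$ and $\sum n_i=0$. The sign of such a substitution is the sign of $\tau$.

\begin{prop}\label{character}
There are a $\Z_p$-linear homomorphism $\varepsilon$ from $L$ to the group of $1$-units of $\cR/\fp$, and constants $c_\sigma\in\breve E^\times$, such that
$$
\log[\varepsilon(b)]=\sum_\sigma\sigma(b)t_\sigma,\qquad t_\sigma=c_\sigma\prod_{i=1}^d\lambda_\sigma(u_i).
$$
The element $\varepsilon(b)$ is $\widetilde S_d$-invariant, and $\gamma^*$ applied in any one variable carries it to $\varepsilon(\gamma b)$.
\end{prop}

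\begin{proof}
Choose $c_0\in\cO_{\breve L}^\times$ with $\varphi^f(c_0)=q\varpi^{-d}c_0$. Put
$$
\theta_j=\sum_{n_1+\dots+n_d=j}\ \prod_iu_i^{q^{n_i}},\qquad\theta=c_0\sum_{j=0}^{d-1}\varpi^{-j}\theta_j.
$$
Since $\varphi^f\theta_j=\theta_{j+d}$, we have $\sum_{n\in\Z}q^{-n}\varphi^{fn}\theta=c_0\prod_i\lambda(u_i)$.

Write $\Tr_{\breve L/\breve{\mathbb Q}_p}(b\theta)=\sum_{a,i}p^i[\alpha_{a,i}]u^a$. With $\mathrm{AH}$ the Artin--Hasse exponential, define
$$
\varepsilon(b)=\prod_{a,i}\mathrm{AH}(\alpha_{a,i}u^a)^{p^i}.
$$
The identity $\log[\mathrm{AH}(z)]=\sum_{n\in\Z}p^{-n}[z]^{p^n}$ gives
$$
\log[\varepsilon(b)]=\sum_{n\in\Z}p^{-n}\varphi^n\Tr(b\theta)=\sum_{j=0}^{f-1}p^{-j}\varphi^j\Tr\Big(bc_0\prod_i\lambda(u_i)\Big).
$$
Expanding the trace yields the stated formula. The map $z\mapsto\log[z]$ is injective on $1$-units, since $\log[z]=0$ forces $z^{p^n}=1$ for large $n$. The remaining assertions therefore follow from the formula.
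\end{proof}

We obtain a local homomorphism $\iota:\Lambda\to\cR$ with $\iota([b])=[\varepsilon(b)]$.

\subsection{Parameters}

For $0\le j<d$, let $v_j^0=(q,\dots,q,1,\dots,1)$, with $j$ entries equal to $q$. These vectors form a basis of $\mathbb Q^d$. If $d\ge2$, there is an element $w_j\in\widetilde S_d$ of sign $-1$ which fixes $v_l^0$ for all $l\ne j$. For $j\geq 1$ it is the transposition $(j,j+1)$. For $j=0$ it acts on exponents by $a\mapsto(qa_d,a_2,\dots,a_{d-1},a_1/q)$.

\begin{lemma}\label{parameters}
There are $r^\circ\in\mathbb R^d_{>0}$, $M\ge0$ and $X_0,\dots,X_{d-1}\in\Lambda$ with the following properties, where $v_j=p^Mv_j^0$.
\begin{enumerate}
\item For $0<t\le1$, the leading term of $\iota(X_j)$ at $tr^\circ$ is $u^{v_j}$ times a unit of $\cO$.
\item If $v=\sum_jv_j$ and $1\ne w\in\widetilde S_d$, then $(wv)\cdot r^\circ>v\cdot r^\circ$.
\end{enumerate}
\end{lemma}

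\begin{proof}
Choose $r$ with $\mathbb Q$-linearly independent coordinates satisfying $r_1<\dots<r_d<qr_1$. Put $r_0=r_d/q$ and $\beta=-\log|\varpi|/(q-1)$. The leading term of $\lambda$ at $s>0$ is $\varpi^{-n}u^{q^n}$ when $q^{n-1}s<\beta<q^ns$. So if $tr_j<\beta<tr_{j+1}$, the leading term of $t_{\mathrm{id}}$ at $tr$ has exponent $v_j^0$. Since $t_{\mathrm{id}}$ is $\widetilde S_d$-invariant, $(wv_j^0)\cdot r>v_j^0\cdot r$ unless $w$ fixes $v_j^0$. This gives (2) for any positive multiple $r^\circ$ of $r$.

Fix $j$, and choose $t$ in the above interval so that $tr_1,\dots,tr_d,\log p$ are $\mathbb Q$-linearly independent. The norm at $tr$ of a non-zero monomial then determines its exponent and the absolute value of its coefficient. The series $t_{\mathrm{id}}$ is a linear combination of the $\log\iota([b])$. By truncating the logarithms and rescaling, we find $g\in\cO[\cO_L]$ such that the leading term of $\iota(g)$ at $tr$ has exponent $v_j^0$.

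The ring $\F[L]$ is perfect, and its ring of ramified Witt vectors is the $p$-adic completion of $\cO[L]$. Write $g=\sum\varpi_E^n[g_n]$ with $g_n\in\F[L]$, so that $\iota(g)=\sum\varpi_E^n[\varepsilon(g_n)]$. For $0\ne z\in\cR/\fp$, we have $|[z]|_{tr}=\exp(-ta\cdot r)$, where $a$ minimizes $a\cdot r$ on the support of $z$. Indeed, $[z]$ is the limit of the $p^n$-th powers of the coefficientwise Teichm\"uller lifts of $z^{1/p^n}$, and the norm is multiplicative. The non-zero terms in the expansion of $\iota(g)$ have distinct norms. Hence some $\varepsilon(g_n)$ has minimal exponent $v_j^0$.

For large $M$, the element $g_n^{p^M}$ lies in $\F[\cO_L]$. Let $X_j\in\cO[\cO_L]$ be a lift of it. Then (1) holds once $r^\circ$ is so small that $|\varpi_E|<\exp(-v_j\cdot r^\circ)$ for all $j$.
\end{proof}

\subsection{Residues}

Put $X=\prod_jX_j$ and $\Lambda_N=\Lambda/(X_0^N,\dots,X_{d-1}^N)$. For a tempered series $F$ in $d$ variables, define
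$$
F^{\mathrm{alt}}=\sum_{w\in\widetilde S_d}\mathrm{sgn}(w)\,wF.
$$
We have $|wF|_r=|F|_{r'}$, where $\prod r_i'=\prod r_i$ and $\max r_i'\to\infty$ as $w$ leaves finite sets. So the sum converges in every $\mathbf M_r$. For $N\ge1$ and $g\in\Lambda$, set
$$
\Res_N^F(g)=\CT\big(F^{\mathrm{alt}}\,\iota(g)\,\iota(X)^{-N}\big).
$$
This is computed in $\mathbf M_{tr^\circ}$ for any $0<t\le1$. It does not depend on $t$, because the inverse of $\iota(X_j)$ is given by the same geometric series for all $t$. Clearly $\Res^F_{N+1}(Xg)=\Res^F_N(g)$.

\begin{lemma}[Reciprocity]\label{reciprocity}
The functional $\Res_N^F$ factors through $\Lambda_N$.
\end{lemma}

\begin{proof}
We must show that $\CT(F^{\mathrm{alt}}H)=0$ for $H=\iota(g)\prod_{l\ne j}\iota(X_l)^{-N}$. Suppose that $d\ge2$. For $l\ne j$, both $\iota(X_l)$ and its leading term are fixed by $w_j$. So the formal sum $H$ is fixed by $w_j$, while $w_jF^{\mathrm{alt}}=-F^{\mathrm{alt}}$. The convergent sum $\sum_ac_{-a}(F^{\mathrm{alt}})c_a(H)$ thus equals its own negative. If $d=1$, then $H$ has non-negative exponents, and $F$ has positive exponents because it is tempered.
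\end{proof}

\begin{lemma}\label{unit}
If $F\in\cR$ is tempered and $F\equiv u^{Nv}\bmod\fp$, then all the $\Res_{N'}^F$ are $\cO$-valued and $\Res_N^F(1)$ is a unit. Consequently $\varpi_E,X_0,\dots,X_{d-1}$ is a system of parameters of $\Lambda$.
\end{lemma}

\begin{proof}
We have $|F^{\mathrm{alt}}|_r\le1$ for all $r$, and letting $t\to0$ gives integrality. By Lemma \ref{parameters}(2), $|F^{\mathrm{alt}}-u^{Nv}|_{tr^\circ}<|u^{Nv}|_{tr^\circ}$ for small $t$. By Lemma \ref{parameters}(1), $\Res_N^F(1)$ is then a unit.

Now take $F=u^v$. The reductions of the $\Res^F_{N'}$ define a non-zero functional on
$$
\varinjlim_{N'}\Lambda_{N'}/\fp=H^d_{(X_0,\dots,X_{d-1})}(\Lambda/\fp).
$$
The ring $\Lambda/\fp$ is a complete local domain of dimension $d$. By the Hartshorne--Lichtenbaum theorem \cite[Th.~3.1]{Ha}, its $d$-th local cohomology with support in an ideal vanishes unless that ideal is primary to the maximal ideal.
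\end{proof}

\begin{prop}\label{residue}
There is a linear map $F\mapsto\mu_F$ from tempered series in $d$ variables to $D$ with the following properties.
\begin{enumerate}
\item $\mu_{\iota(g)F}=g\mu_F$ for $g\in\Lambda$, and $\mu_{t_\sigma F}=\partial_\sigma\mu_F$.
\item Let $F$ be $\cA$-valued and let $\Phi\in\cA^\times$. If $|\Phi^nF^{\mathrm{alt}}|_{|\varpi|^nr^\circ}$ is bounded for $n\ge0$, then $|\Phi^n\mu_F(\phi)|\le C\sup|\phi|$ for all $n\ge0$ and $\phi\in\LP_n$.
\item For $\phi\in\LP$, the map $F\mapsto\mu_F(\phi)$ is bounded for each tempered norm.
\item If $F$ is as in Lemma \ref{unit}, then $\mu_F$ is a non-zero element of $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{unit}, $\Lambda_N$ is a finite free complete intersection over $\cO$, and $X:\Lambda_N\to\Lambda_{N+1}$ is injective modulo $\fp$. So we can choose $\Lambda_N$-bases $\mathrm{tr}_N$ of $\mathrm{Hom}_{\cO}(\Lambda_N,\cO)$ with $\mathrm{tr}_{N+1}(Xg)=\mathrm{tr}_N(g)$. Define $\mu_N\in\Lambda_N[1/p]$ by
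$$
\Res_N^F(g)=\mathrm{tr}_N(\mu_Ng).
$$
The $\mu_N$ are compatible under projection. The map $D\to\varprojlim\Lambda_N[1/p]$ is injective, being restriction to a formal neighbourhood of a non-empty finite subset of the polydisc. We show that $(\mu_N)$ comes from an element $\mu_F\in D$.

Assume the hypothesis of (2). For a scalar series with tempered parameters $(M,\epsilon)$, it holds with $\Phi=\varpi^{\lceil dM\rceil}$. Put $N_n=\lceil|\varpi|^{-n}\rceil$. Computing $\Res^F_{N_n}$ at $|\varpi|^nr^\circ$ shows that the $\Phi^n\mu_{N_n}$ are bounded. Choose lifts $\widetilde\mu_n$ of $\mu_{N_n}$ with coordinates in $\Lambda[1/p]$ so that the $\Phi^n\widetilde\mu_n$ are bounded. Since $\Lambda_{N_n}$ is torsion free, the coordinates of $\Phi^n(\widetilde\mu_{n+1}-\widetilde\mu_n)$ lie in $p^{-C}\mathfrak m_\Lambda^{N_n}$. On a closed subpolydisc, $\mathfrak m_\Lambda^{N_n}$ is doubly exponentially small in $n$. Hence $\widetilde\mu_n$ converges in $D$, and its limit is $\mu_F$.

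Let $\mathfrak a_l$ be the ideal generated by the $[b]-1$ with $b\in\varpi^l\cO_L$. Then $\mathfrak a_l^h$ kills $\LP_l$, and $\mathfrak m_\Lambda^N\subset(p)+\mathfrak a_l$ for $N\ge C|\varpi|^{-l}$. So there is $\epsilon'>0$ such that
$$
|g(\phi)|\le Cp^{-\epsilon'N|\varpi|^l}\sup|\phi|\qquad\text{for }g\in\mathfrak m_\Lambda^N,\ \phi\in\LP_l.
$$
Apply this to the terms of
$$
\Phi^l\mu_F=\Phi^l\widetilde\mu_l+\sum_{n\ge l}\Phi^{l-n}\cdot\Phi^n(\widetilde\mu_{n+1}-\widetilde\mu_n).
$$
This proves (2). All bounds are linear in the bound assumed on $F$, which proves (3).

The first formula in (1) holds in each $\Lambda_N[1/p]$, because $\iota(g)$ is $\widetilde S_d$-invariant. For the second, approximate $\partial_\sigma$ by truncated logarithms $g_k\in\Lambda[1/p]$. Then $g_k\to\partial_\sigma$ in $\Lambda_N[1/p]$ and $\iota(g_k)\to t_\sigma$ in $\mathbf D_{r^\circ}$, and $(t_\sigma F)^{\mathrm{alt}}=t_\sigma F^{\mathrm{alt}}$. Part (4) follows from Lemma \ref{unit}.
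\end{proof}

\subsection{Supports}

Enumerate the embeddings of $L$ as $\sigma_1,\dots,\sigma_d$, and define
$$
\psi_0(b)=[\varepsilon(b)](\be_{\sigma_1},\dots,\be_{\sigma_d}).
$$
Every $t_\sigma$ vanishes at this point, so $\psi_0$ is a smooth character of $L$. By Proposition \ref{character}, it does not depend on the enumeration, and
\begin{equation}\label{multilinear}
[\varepsilon(b)](y_1\be_{\sigma_1},\dots,y_d\be_{\sigma_d})=\psi_0(by_1\cdots y_d).
\end{equation}
For $x\in L$, write $\eta_x$ for the character $b\mapsto\psi_0(bx)$ of $\cO_L$.

A series is \emph{elementary at $(\sigma,y)$} if it equals $aJ/\xi_{\sigma,y}^{h_\sigma}$ with $a\in u\bA[1/p]$. Such a series is tempered.

\begin{lemma}\label{support}
Let $H=\prod_iF_i(u_i)$, where each $F_i$ is either elementary at some $(\sigma_i,y_i)$ or is $J$ times a tempered series. Suppose that $\mu_H$ is non-zero on $\eta\cdot\Pol$. Then all the $F_i$ are elementary, the $\sigma_i$ are distinct, and $\eta=\eta_x$ for some $x\in y_1\cdots y_dU$.
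\end{lemma}

\begin{proof}
If some $\sigma$ is not among the $\sigma_i$, then each $F_i$ is $\lambda_\sigma^{h_\sigma}$ times a tempered series. So $\mu_H$ is a multiple of $\partial_\sigma^{h_\sigma}$ and vanishes on $\LP$. This proves the first two assertions.

Put $\xi_i=\xi_{\sigma_i,y_i}(u_i)^{h_{\sigma_i}}$. Then $\xi_iH$ is $t_{\sigma_i}^{h_{\sigma_i}}$ times a tempered series. Let $\mathcal Q$ be the quotient of the $p$-adic Banach algebra $\cR[1/p]$ by the closure of $(\xi_1,\dots,\xi_d)$. By Proposition \ref{residue}(1) and (3), for each $\phi\in\LP$ the map $F\mapsto\mu_{FH}(\phi)$ is a bounded functional on $\mathcal Q$.

Suppose that $\eta$ is not one of the finitely many $\eta_x$ with $x\in y_1\cdots y_dU$. After a finite extension of scalars, there is an element $g$ of the group algebra of $\cO_L$ which vanishes at all these $\eta_x$ but not at $\eta$. A bounded character of $\mathcal Q$ has $|u_i|<1$, since $\xi_i$ is a power of $u_i$ modulo $\fp$. It is therefore evaluation at a point of $\prod_iy_iU\be_{\sigma_i}$, and it kills $\iota(g)$ by \eqref{multilinear}. By the spectral radius formula, $\|\iota(g)^n\|^{1/n}\to0$ in $\mathcal Q$.

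On the other hand, $g$ acts invertibly, by translations, on the finite-dimensional space $\eta\cdot\Pol$. For $\phi$ in this space,
$$
\mu_H(\phi)=\mu_{\iota(g)^nH}(g^{-n}\phi)\longrightarrow0,
$$
which is a contradiction.
\end{proof}

\begin{thm}\label{distribution}
The character $\psi_0$ is non-trivial, and there is $\mu\in\cA\otimes_ED$ such that:
\begin{enumerate}
\item $|\chi(\varpi)^n\mu(\phi)|\le C\sup|\phi|$ for all $n\ge0$ and $\phi\in\LP_n$;
\item $\mu(\Pol)=0$, and $\mu(\eta_x\cdot\Pol)\subset\Cp\,\chi(x)$ for all $x\in L^\times$;
\item $\mu(\eta_{x_0})\ne0$ for some $x_0$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: a formula for $\mu_F$.} Fix $n_0\ge0$. Let $F_1,\dots,F_d$ be tempered series of type $\chi$ whose values vanish at all $(\sigma,y)$ with $\val(y)\ge-n_0$. Put $F=\prod_iF_i(u_i)$, the product being taken in $\cA$. The series $\kappa_nF_i$ has only finitely many non-zero values. By Lemma \ref{divisors}, we can write it as a finite sum
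$$
\kappa_nF_i=\sum_{(\sigma,y)}\chi(y)F^{(n)}_{i,\sigma,y}+JF_i',
$$
where $F_i'$ is tempered and $F^{(n)}_{i,\sigma,y}$ is elementary at $(\sigma,y)$. We choose each elementary series to depend only on the value of $\kappa_nF_i$ at $(\sigma,y)$. Now apply Lemma \ref{divisors}(3), Proposition \ref{residue}(3) and Lemma \ref{support}. For $\phi\in\eta\cdot\Pol$ they give
\begin{equation}\label{expansion}
\mu_F(\phi)=\lim_{n\to\infty}\ \sum\chi(y_1\cdots y_d)\,\mu_{\prod_iF^{(n)}_{i,\sigma_i,y_i}(u_i)}(\phi).
\end{equation}
The sum is over the tuples $(\sigma_i,y_i)_i$ such that the $\sigma_i$ are distinct, every $\val(y_i)<-n_0$, and $\eta=\eta_x$ for some $x\in y_1\cdots y_dU$. The same formula holds for scalar series, with $\chi$ replaced by $1$.

\emph{Step 2: a scalar series.} The series $Z_{n_0}$ is a power of $u$ modulo $\fp$. For large $N$, choose $a_i>0$ so that the series $G_i=u^{a_i}Z_{n_0}$ satisfy
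$$
G:=\prod_iG_i(u_i)\equiv u^{Nv}\bmod\fp.
$$
Then $\mu_G$ is a non-zero bounded measure. Since $\cO_L$ has no bounded Haar measure, $\mu_G(\eta)\ne0$ for some $\eta\ne1$. By \eqref{expansion}, $\eta=\eta_{x_0}$ with $\val(x_0)<-n_0$. In particular, $\psi_0$ is non-trivial.

We can therefore take $n_0$ so large that $\val(x)<-n_0$ and $\eta_x=\eta_{x'}$ together imply $x'\in xU$. Let $G$ and $x_0$ be chosen for this $n_0$. Then \eqref{expansion} shows that $\mu_F$ satisfies (2) for every $F$ as in Step 1.

\emph{Step 3: conclusion.} For $\eta=\eta_{x_0}$, the pairs occurring in \eqref{expansion} satisfy $\val(x_0)\le\val(y_i)<-n_0$. They lie in a finite set $\Omega$. Let $F_0$ be given by Proposition \ref{sections} for this $\Omega$, and put $F_i=G_iF_0$. These series satisfy the hypotheses of Step 1, and $F_i$ has the same values as $G_i$ on $\Omega$. So \eqref{expansion} gives
$$
\mu_F(\eta_{x_0})=\chi(x_0)\,\mu_G(\eta_{x_0})\ne0.
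$$

It remains to prove (1) for $\mu=\mu_F$. For $w\in\widetilde S_d$, the norm of $wF$ at $|\varpi|^nr^\circ$ is the norm of $F$ at a point $r'$ with $\prod r_i'=q^{-n}\prod r_i^\circ$. Choose integers $n_i$ with $q^{-n_i}\le r_i'<q^{1-n_i}$. Then $n-\sum n_i$ is bounded independently of $n$ and $w$. Each $F_i$ has growth $\chi$, so $|\chi(\varpi)^nF|_{r'}\le C$. Proposition \ref{residue}(2) now applies with $\Phi=\chi(\varpi)$.
\end{proof}

\section{Invariant norms}

We first pass from distributions to Kirillov modules of $P_L$ by Fourier transform. We then embed the Kirillov module of a quasi-split group in a tensor product of these, and show that Emerton's condition implies \eqref{WA} for each factor.

\subsection{The mirabolic group}\label{mir}

\begin{thm}\label{mirabolic}
If $\chi$ satisfies \eqref{WA}, then $\cK(\chi)\otimes\Pol$ admits a $P_L$-invariant norm. More generally, a finite tensor product of such modules, for fields $L_i$, admits a $\prod_iP_{L_i}$-invariant norm.
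\end{thm}

\begin{proof}
Up to isomorphism the module does not depend on $\psi$, so take $\psi=\psi_0^{-1}$. Put $\widehat\phi(x)=\int_L\phi(z)\psi(zx)\,dz$. Consider the surjection
$$
\cA^\vee\otimes C_c^\infty(L)\otimes\Pol\to\cK(\chi)\otimes\Pol,\qquad\alpha\otimes\phi\otimes Q\mapsto\alpha(\chi(x))\,\omega_L(x)\,\widehat\phi(x)\otimes Q.
$$
It is equivariant if $(b,a)$ acts on $\cA^\vee$ by the transpose of $\chi(a)$, and on $\phi$ and $Q$ by $z\mapsto(z-b)/a$. With $\mu$ as in Theorem \ref{distribution}, define a $\Cp$-valued functional on the source by
$$
\ell(\alpha\otimes\phi\otimes Q)=\alpha\big(\mu(\phi Q|_{\cO_L})\big).
$$

We check that $\ell$ descends. The $\chi(x)$ with $x$ near $0$ span $\cA$. So a locally constant function $A:L\to\cA^\vee$ with $A(x)(\chi(x))=0$ on $L^\times$ vanishes near $0$. The kernel of the surjection is therefore spanned by the tensors for which $\widehat\phi$ is supported in a coset $xU$ and $\alpha(\chi(x))=0$. For these, $\phi|_{\cO_L}$ is a combination of the $\eta_{x'}$ with $x'\in xU$, and $\ell$ vanishes by Theorem \ref{distribution}(2).

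Next, $\ell$ is bounded on every $P_L$-orbit. It suffices to check this for the generators $\alpha\otimes1_{\cO_L}\otimes Q$. For $\val(a)\ge0$, the translates by $(b,a)$ are controlled by Theorem \ref{distribution}(1). For $\val(a)<0$, the translated function restricts to an element of $\Pol$ on $\cO_L$, so $\ell$ vanishes. Finally, by Theorem \ref{distribution}(3), $\ell$ is non-zero on $C_c^\infty(L^\times)\otimes1$.

Thus $\|v\|=\sup_{g\in P_L}|\ell(gv)|$ is an invariant seminorm which is non-zero on $C_c^\infty(L^\times)\otimes1$. It is a norm, because every non-zero submodule contains this space. Indeed, a small open subgroup of $L$ acts unipotently on the span of the translates of a given non-zero vector. So the submodule contains some $f\otimes1$ with $f\ne0$. Twisted averages over compact open subgroups of $L$, followed by dilations, produce all of $C_c^\infty(L^\times)\otimes1$.

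For a tensor product, apply the same argument to the product of the functionals $\ell$.
\end{proof}

\subsection{Newton points}

Let $G\supset B=TN$ be as in the introduction. Let $A$ be the maximal split subtorus of $T$, let $\mathfrak a^*=X^*(A)\otimes\mathbb R$, and let $W$ be the relative Weyl group. If $V$ has highest weight $\xi$ and $\rho$ is the half sum of the positive absolute roots, put $\mu_V=(\xi+\rho)|_A$. Let $M$ be a standard Levi subgroup with split centre $A_M$. A character $\omega$ of the centre of $M$ defines $\nu(\omega)\in\mathfrak a_M^*\subset\mathfrak a^*$ by
$$
\langle\nu(\omega),\lambda\rangle=-v_p(\omega(\lambda(p))),\qquad\lambda\in X_*(A_M).
$$
Suppose that $\pi$ is a subquotient of $i_P^G\tau$, with $\tau$ irreducible and supercuspidal of central character $\omega_\tau$. The \emph{Newton point} of $\pi$ is $\nu=\nu(\omega_\tau)$. It is well defined up to $W$.

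\emph{Emerton's condition} on $\pi\otimes V$ asks that $\langle\mu_V-\nu(\omega),\lambda\rangle\ge0$ for every standard parabolic $P$ with Levi subgroup $M$, every central exponent $\omega$ of $r_P\pi$, and every dominant $\lambda\in X_*(A_M)$. It holds whenever $\pi\otimes V$ has an invariant norm \cite[Lemma 4.4.2]{Em}. For $\mathrm{GL}_n$, the next result is due to Hu \cite{Hu}.

\begin{prop}\label{emerton}
Let $\pi$ be irreducible and generic. Then $\pi\otimes V$ satisfies Emerton's condition if and only if $\nu$ lies in the convex hull of $W\mu_V$.
\end{prop}

\begin{proof}
By the geometric lemma \cite{BZ}, each $\nu(\omega)$ is the projection of an element of $W\nu$. This proves sufficiency.

Conversely, choose an embedding $\pi\subset i_P^G\tau$, where $P$ has Levi subgroup $M$. By \cite{Ro}, $\tau$ is generic. Let $P^+$ be a parabolic subgroup with Levi subgroup $M$ whose closed chamber contains $\nu$. We claim that $\pi\subset i_{P^+}^G\tau$.

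Follow a minimal gallery from $P$ to $P^+$. Let $P',P''$ be consecutive terms, separated by a root $\beta$ which is positive for $P''$. Then $\langle\nu,\beta^\vee\rangle\ge0$. Let $I'$ and $I''$ be the corresponding inductions of $\tau$ to the Levi subgroup $M_\beta$ in which $M$ is maximal. If they are semisimple, then they are isomorphic.

Otherwise we use \cite[Th.~8.1]{Sh}. Up to a character of $M_\beta$, we have $\tau=\tau_0\otimes\delta_{P''\cap M_\beta}^s$, where $s$ is a non-zero rational number and $\tau_0$ is fixed by the reflection in $\beta$. The inductions have length two, and for $s>0$ the subrepresentation of $I''$ is generic and its Langlands quotient is not. The central character of $\tau_0$ has order at most two on $\beta^\vee$. So $s$ has the sign of $\langle\nu,\beta^\vee\rangle$, and hence $s>0$. The two constituents occur in the opposite order in $I'$.

In all cases there is a map $I'\to I''$ whose kernel is not generic. Its induction to $G$ is injective on $\pi$, by \cite{Ro} again. This proves the claim.

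After conjugation, $P^+$ is standard and $\nu$ is dominant, and $\omega_\tau$ is an exponent of $r_{P^+}\pi$. Let $\lambda$ be a dominant cocharacter of $A$. Its projection $\lambda_M$ to $\mathfrak a_M$ is dominant, so
$$
\langle\nu,\lambda\rangle=\langle\nu,\lambda_M\rangle\le\langle\mu_V,\lambda_M\rangle\le\langle\mu_V,\lambda\rangle.
$$
Hence $\nu$ lies in the convex hull of $W\mu_V$.
\end{proof}

\subsection{Quasi-split groups}\label{qs}

\begin{thm}\label{main}
Let $\tau$ be an irreducible supercuspidal representation of a Levi subgroup of $G$, and let $\pi$ be a subrepresentation of $i_P^G\tau$. If the Newton point $\nu$ lies in the convex hull of $W\mu_V$, then $\Kir(\pi,V)$ admits a $B$-invariant norm. In particular, this holds if $\pi$ is irreducible and generic and $\pi\otimes V$ satisfies Emerton's condition.
\end{thm}

\begin{proof}
The last assertion follows from the first by Proposition \ref{emerton}. Twisted coinvariants are exact, so $\Kir$ preserves injections. We may thus assume that $\pi=i_P^G\tau$ and that $\pi$ is generic.

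\emph{Step 1: the centre.} Embed the centre $Z$ in an induced torus $Z'$, and let $\widetilde G$ be the group of points of $(G\times Z')/Z$. Extend $V$ to $\widetilde G$. Choose an irreducible supercuspidal $\widetilde\tau$ whose restriction contains $\tau$. Its induction $\widetilde\pi$ contains $\pi$. After twisting $\widetilde\tau$ by an unramified character of $\widetilde G/G$, the central character of $\widetilde\pi\otimes V$ is unitary, and then the hypothesis holds for $\widetilde G$. So we may assume that $Z$ is an induced torus.

Let $i$ run over the Galois orbits of absolute simple roots, and let $L_i$ be the field of definition of a root in the orbit $i$. The roots $\alpha_\sigma$ of this orbit are indexed by the embeddings $\sigma$ of $L_i$. An extension of induced tori splits. So we have $T=Z\times\prod_iz_i(L_i^\times)$ for algebraic homomorphisms $z_i$, with $\alpha_\sigma(z_i(x))=\sigma(x)$ and with the other simple roots trivial on $z_i$. Thus
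$$
B/N'=Z\times\prod_iP_{L_i}.
$$
The group $T$ permutes the non-degenerate characters transitively, and each $\pi_{N,\psi}$ is a line \cite{Ro}. Hence $\Kir(\pi)$ is the space of restrictions to $\prod_iL_i^\times$ of the Whittaker functions $\mathcal W_v$, $v\in\pi$, for one fixed $\psi$. The centre $Z$ acts on $\Kir(\pi,V)$ by a unitary character.

\emph{Step 2: the algebraic part.} Put $h_\sigma=\langle\xi+\rho,\alpha_\sigma^\vee\rangle$. Let $h_i$ be the sum of these integers over the orbit $i$, and let $\Pol_i$ be the space of polynomials on $L_i$ which they define. As a module over $\mathfrak n=\mathrm{Lie}\,N\otimes\Qb$, the dual $V^\vee$ is the quotient of $U(\mathfrak n)$ by the left ideal generated by the $e_{\alpha_\sigma}^{h_\sigma}$. Its $[\mathfrak n,\mathfrak n]$-coinvariants form the truncated polynomial ring $\Qb[e_{\alpha_\sigma}]/(e_{\alpha_\sigma}^{h_\sigma})$. Dualizing gives
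$$
V^{N'}\cong\xi\otimes\bigotimes_i\Pol_i.
$$

\emph{Step 3: the smooth part.} We argue as in \cite[\S6]{CS}. Let $Q_i=M_iN_i$ be the maximal parabolic subgroup which omits the orbit $i$, so that $z_i$ is central in $M_i$. Let $\psi_i$ be the character of $N$ which is trivial on $N_i$ and equals $\psi$ on $N\cap M_i$. The space $\mathcal J_i=\pi_{N,\psi_i}$ is finite-dimensional. Let $\cA_i$ be the image of $\Qb[L_i^\times]$ in $\mathrm{End}(\mathcal J_i)$, and let $\chi_i^0:L_i^\times\to\cA_i^\times$ be the tautological map. We claim that
\begin{equation}\label{embedding}
\Kir(\pi)\subset\bigotimes_i\cK(\chi_i^0\omega_{L_i}^{-1}).
\end{equation}
If $\cA_i=0$, the $i$-th factor is read as $C_c^\infty(L_i^\times)$.

The Jacquet module $\pi_{N_i}$ has finite length, so it is killed by a non-zero polynomial in $z_i(\varpi_i)$. This polynomial sends $v$ to a finite sum of vectors $nv'-v'$ with $n\in N_i$. The Whittaker functions of such vectors vanish for small $x_i$, uniformly in the other variables. Moreover, $\mathcal W_v$ vanishes for large $x_i$ and is invariant under an open subgroup. So the slices of $\mathcal W_v$ in the variable $x_i$ span a finite-dimensional space. It follows that $\mathcal W_v$ is a finite sum of products of functions of one variable. It therefore suffices to check \eqref{embedding} on slices, that is, on the functions $x\mapsto\mathcal W_v(z_i(x))$.

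If $v$ maps to zero in $\mathcal J_i$, it is a sum of vectors $nv'-\psi_i(n)v'$ with $n\in N$, and the slice vanishes near $0$. For arbitrary $v$, the germ of the slice at $0$ is thus killed by the kernel of $\Qb[L_i^\times]\to\cA_i$. It is then the germ of $\alpha\circ\chi_i^0$ for some $\alpha\in\cA_i^\vee$. This proves \eqref{embedding}.

Let $\beta_i$ be an unramified character of $L_i^\times$ with the same absolute value as $(\xi\delta_{N'}^{-1})\circ z_i$, and put $\chi_i=\chi_i^0\omega_{L_i}^{-1}\beta_i$. By Step 2 and \eqref{embedding}, $\Kir(\pi,V)$ embeds in the twist of
$$
\bigotimes_i\big(\cK(\chi_i)\otimes\Pol_i\big)
$$
by a unitary character. A factor $C_c^\infty(L_i^\times)$ may be enlarged to $\cK(1)$, and the trivial character satisfies \eqref{WA}. By Theorem \ref{mirabolic}, it remains to check \eqref{WA} for $\chi_i$ and $h_i$ when $\cA_i\neq0$.

\emph{Step 4: the slopes.} Let $\lambda_i\in X_*(A)$ be the restriction of $z_i$ to $\Qp^\times$, and let $d_i=[L_i:\Qp]$. The slopes of $\chi_i$ are the values of $v_p$ on the eigenvalues of $\chi_i(p)$. On each $\cO_{L_i}^\times$-isotypic part, $\cA_i$ is generated by one operator. So, counted with multiplicity, the eigenvalues on $\cA_i$ are among those on $\mathcal J_i$.

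By the geometric lemma, $r_{Q_i}\pi$ is filtered by inductions of conjugates $w\tau$, with $w$ running through distinct cosets $W_{M_i}w$. Each contributes at most a line to $\mathcal J_i$. On this line, $\lambda_i(p)$ acts with valuation $-\langle\rho+w\nu,\lambda_i\rangle$. The characters $\omega_{L_i}^{-1}$, $\delta_{N'}^{-1}$ and $\xi$ contribute $d_i$, $\langle2\rho,\lambda_i\rangle-d_i$ and $\langle\xi,\lambda_i\rangle$ respectively. The stabilizer of $\lambda_i$ in $W$ is $W_{M_i}$. So the slopes of $\chi_i$ are the numbers
$$
s_\lambda=\langle\mu_V,\lambda_i\rangle-\langle\nu,\lambda\rangle,
$$
where $\lambda$ runs through a subset of the orbit $W\lambda_i$.

We show that $\sum_{\lambda\in S}s_\lambda\ge(|S|-1)h_i$ for every $S\subset W\lambda_i$. This system of inequalities is $W$-invariant and affine in $\nu$, so we may assume that $\nu=\mu_V$. Then $s_{\lambda_i}=0$, and it suffices to show that $s_\lambda\geq h_i$ for $\lambda\ne\lambda_i$.

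The difference $\lambda_i-\lambda$ is a Galois-invariant combination of absolute simple coroots with non-negative integer coefficients. It involves a coroot of the orbit $i$. Otherwise it would be orthogonal to $\lambda_i$ for a Weyl-invariant inner product, although $\lambda$ and $\lambda_i$ have the same length. By Galois invariance, it involves every coroot of the orbit $i$. Hence
$$
s_\lambda=\langle\xi+\rho,\lambda_i-\lambda\rangle\ge\sum_\sigma\langle\xi+\rho,\alpha_\sigma^\vee\rangle=h_i.\qedhere
$$
\end{proof}

\begin{cor}\label{typeA1}
Suppose that $N$ is abelian, and let $\pi$ be irreducible and generic. Then $\pi\otimes V$ has a $G$-invariant norm if and only if it satisfies Emerton's condition.
\end{cor}

\begin{proof}
Only sufficiency needs proof. Since $N'=1$, the module $\Kir(\pi,V)$ is a non-zero quotient of $\pi\otimes V$. So Theorem \ref{main} gives a non-zero $B$-invariant seminorm $\|\cdot\|$ on $\pi\otimes V$. Write $G=BG_0$ with $G_0$ a compact open subgroup. The $G_0$-orbit of a vector is a bounded subset of a finite-dimensional space. Hence $v\mapsto\sup_{g\in G}\|gv\|$ is finite, and it is a non-zero $G$-invariant seminorm. It is a norm because $\pi\otimes V$ is irreducible \cite{Pr}.
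\end{proof}

\end{document}
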